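\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{cond}{Conditions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\cv}{\mathbf{c}}
\newcommand{\nv}{\mathbf{n}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\alv}{\boldsymbol{\alpha}}
\newcommand{\bev}{\boldsymbol{\beta}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Int}{\mathfrak{J}}
\newcommand{\Ma}{\mathfrak{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

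\title[Diagonal quadrics in prime variables]{On systems of diagonal quadrics in prime variables at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the number of prime solutions of a non-singular system of $r\geq 2$ diagonal quadratic equations in $4r$ variables. In particular, eight primes suffice for a pair of equations. The minor arc estimate holds for arbitrary bounded weights. It is proved by applying the inverse theorem for the Gowers norms to the exponential sums themselves.
\end{abstract}

\maketitle

\section{Introduction}

An exponential sum of length $X$ has mean square $X$. If the circle method is run with absolute values on the minor arcs, the number of variables must therefore exceed twice the total degree of the equations. This limit is known as the square-root or convexity barrier (see \cite{Wool} for a discussion). We study it for the system
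\begin{equation}\label{sys}
\cv_1x_1^2+\cv_2x_2^2+\dots+\cv_sx_s^2=\nv
\end{equation}
of $r$ equations, where $\cv_1,\dots,\cv_s,\nv\in\Z^r$ and the $x_j$ are primes. Here the barrier is the inequality $s\geq 4r+1$.

Hua \cite{Hua38} reached it for one equation with his theorem on five squares of primes. The same argument, combined with H\"older's inequality, handles non-singular systems in $4r+1$ primes. We are not aware of any earlier asymptotic formula for such systems with fewer prime variables. We show that one variable can be removed as soon as there are two equations.

\begin{cond}\ \\
(i) $r\geq 2$ and $s=4r$,\\
(ii) any $r$ of the vectors $\cv_1,\dots,\cv_s$ are linearly independent.
\end{cond}

Condition (ii) says that the homogeneous system defines a smooth complete intersection. Let $Z(\nv;X)$ count the solutions of \eqref{sys} in primes $p_j\leq X$, each with weight $\log p_1\cdots\log p_s$.

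\begin{thm}\label{main}
Under the conditions above we have, for every $A>0$ and uniformly in $\nv\in\Z^r$,
\[
Z(\nv;X)=\Sing(\nv)\,\Int(\nv/X^2)\,X^{2r}+O\big(X^{2r}(\log X)^{-A}\big).
\]
Here $\Sing$ and $\Int$ are the absolutely convergent singular series and singular integral in \eqref{SJ}. The implied constant depends on $A$ and the $\cv_j$.
\end{thm}

A local-global principle follows.

\begin{cor}\label{cor}
Assume the conditions above and fix $\nv$. Suppose that \eqref{sys} is soluble in $p$-adic units for every prime $p$, and that the homogeneous system is soluble in positive reals. Then for large $X$ there are $\gg X^{2r}(\log X)^{-4r}$ solutions of \eqref{sys} in primes up to $X$.
\end{cor}

For example, the pair
\begin{align*}
p_1^2+p_4^2+p_6^2+p_7^2&=p_2^2+p_3^2+p_5^2+p_8^2,\\
p_1^2+4p_4^2+6p_6^2+7p_7^2&=2p_2^2+3p_3^2+5p_5^2+8p_8^2
\end{align*}
has $\gg X^4(\log X)^{-8}$ solutions in primes up to $X$.

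The assumption $r\geq2$ is essential to the method, which says nothing about sums of four squares of primes. Remark \ref{rem} gives the reason.

More is known when the variables are unrestricted integers. Cook \cite{Cook} treated pairs of diagonal quadrics in nine variables, and Br\"udern and Cook \cite{BC} treated $r$ of them in $4r+1$ variables. For quadrics that need not be diagonal, Li, Rydin Myerson and Vishe \cite{LRV} dealt with pairs in ten variables, and Kim and Yeon \cite{KY} have recently reached $4r+1$ for all $r$. Chapman \cite{Chap} solved diagonal systems in dense sets of integers, again with $4r+1$ variables. The barrier was passed for a single quadric by Kloosterman \cite{Klo}, and for certain diagonal systems with proportional columns by Matthiesen \cite{Mat} and by Browning and Munshi \cite{BM}. These last arguments rest on Poisson summation or on the multiplicative structure of binary forms, and neither is available for prime variables.

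We look for cancellation in the integral over the minor arcs. Its integrand is a product of $4r$ exponential sums, evaluated at linear forms in $r$ variables. For $r\geq2$ no two of these forms are proportional, so the integral is controlled by the Gowers norms of the exponential sums, viewed as functions on the circle. By the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, the only obstruction is a nilsequence on the circle with much of its Fourier mass on the squares. We show that a genuinely non-abelian nilsequence spreads its Fourier mass evenly over the residue classes modulo most primes. The squares miss about half of these classes, so the obstruction cannot occur.

\section{Notation and remarks}

We put $e(x)=e^{2\pi ix}$, $\T=\R/\Z$ and $\LL=\log X$, and take $X$ to be large. The norm $|\cdot|$ of a vector is the maximum norm, $|E|$ is the measure of a set $E$, and $\tau$ is the divisor function. A function $g$ on $\T$ has Fourier coefficients $\widehat g(n)=\int_\T g(\beta)e(-n\beta)\,d\beta$. Its Gowers norms are given by
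\[
\|g\|_{U^k}^{2^k}=\int_{\T^{k+1}}\Delta_{h_1}\cdots\Delta_{h_k}g(\beta)\,d\beta\,d\mathbf h,
\qquad \Delta_hg(\beta)=g(\beta+h)\overline{g(\beta)}.
\]
Constants implied by $\ll$ may depend on the $\cv_j$.

Set $L_j(\alv)=\cv_j\cdot\alv$. By condition (ii), any $k\leq r$ of these forms define a measure preserving map $\T^r\to\T^k$. We use this without further comment.

For weights with $|f_j(x)|\leq1$ we define
\[
F_j(\beta)=\sum_{1\leq x\leq X}f_j(x)e(\beta x^2),\qquad u_j=X^{-1/2}F_j.
\]
Then $\|u_j\|_2\leq1$, and $u_j$ has Lipschitz constant at most $X^3$. Most of the paper is devoted to the following estimate.

\begin{thm}\label{minor}
Assume conditions (i) and (ii). There is $c=c(r)>0$ with the following property. Let $2\leq K\leq\exp(\LL^c)$ and $|\nv|\leq X^3$. Let $\Ma\subset\T^r$ have measure at most $1/X$ and contain every $\alv$ with $\min_j|F_j(L_j(\alv))|>X/K$. Then
\[
\int_{\T^r\setminus\Ma}\prod_{j=1}^sF_j(L_j(\alv))\,e(-\nv\cdot\alv)\,d\alv\ll X^{2r}\LL^{7r+4}K^{-1/(s+1)}.
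\]
\end{thm}

\begin{remark}\label{rem}
If $\|F_j\|_\infty\leq X/K$ for a single $j$, we may take $\Ma=\emptyset$, and the theorem bounds the whole weighted count of solutions. This applies, with $K$ any power of $\LL$, when one weight is the M\"obius function and the others are arbitrary.

For $r=1$ the statement is false. With M\"obius weights, the equation $x_1^2+x_2^2=x_3^2+x_4^2$ has weighted count $\|F_1\|_4^4\geq\|F_1\|_2^4\gg X^2$.
\end{remark}

For the primes we need the sum
\[
S(\beta)=\sum_{p\leq X}(\log p)\,e(\beta p^2).
\]
We write $\Ma(P)$ for the union of the boxes $|\alv-\av/q|\leq PX^{-2}$ in $\T^r$ with $q\leq P$ and $(\av,q)=1$.

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{minor} and the major arc evaluation in Proposition \ref{major}. The other input is the estimate of Vinogradov and Hua \cite[Theorem 10]{Hua}. Combined with Dirichlet's approximation theorem, it gives for each $B>0$ a number $B'$ such that
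\begin{equation}\label{vin}
|S(\beta)|>X\LL^{-B}\quad\Longrightarrow\quad|q\beta-a|\leq\LL^{B'}X^{-2}\ \text{ for some }a\in\Z,\ 1\leq q\leq\LL^{B'}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\Int$ has compact support, so we may assume $|\nv|\leq X^3$. By orthogonality,
\[
Z(\nv;X)=\int_{\T^r}\prod_{j=1}^sS(L_j(\alv))\,e(-\nv\cdot\alv)\,d\alv.
\]
Take $F_j=S/\LL$ for all $j$, and put
\[
B=(s+1)(A+11r+4),\qquad K=\LL^B,\qquad P=\LL^{rB'+3A+1}.
\]
Suppose that $|F_j(L_j(\alv))|>X/K$ for all $j$. Then \eqref{vin} gives denominators $q_1,\dots,q_r\leq \LL^{B'}$ for $L_1(\alv),\dots,L_r(\alv)$. With $q=|\det(\cv_1,\dots,\cv_r)|\,q_1\cdots q_r$, Cramer's rule shows that $q\alv$ is within $O(\LL^{rB'}X^{-2})$ of $\Z^r$. Hence $\alv\in\Ma(P)$.

Also $|\Ma(P)|\ll P^{2r+1}X^{-2r}$, so Theorem \ref{minor} applies. The complement of $\Ma(P)$ contributes
\[
\ll\LL^sX^{2r}\LL^{7r+4-B/(s+1)}=X^{2r}\LL^{-A}.
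\]
By Proposition \ref{major}, the set $\Ma(P)$ gives the main term with an error $O(X^{2r}P^{-1/3})$, which is acceptable.
\end{proof}

\section{A general theorem on the spectrum of nilsequences}\label{sec-loops}

Our nilsequences live on the circle and come from closed orbits of nilflows. For a Lie algebra $\fg$ we write $\fg_1=\fg$ and $\fg_{i+1}=[\fg_i,\fg]$. Let $t\geq1$ and $D,M\geq2$. A \emph{loop} of step $t$, dimension $D$ and complexity $M$ is a function
\[
\chi(\alpha)=\Phi(\exp(\alpha Y))\qquad(\alpha\in\T)
\]
built from the following data.
\begin{itemize}
\item[(L1)] A Lie algebra $\fg$ with underlying space $\R^d$, $d\leq D$, such that $\fg_{t+1}=0$ and the structure constants are integers of size at most $M$. We write $G=\exp\fg$ for the simply connected group.
\item[(L2)] A subgroup $\Gamma\subset G$ with $m\Z^d\subset\log\Gamma\subset m^{-1}\Z^d$ for some positive integer $m\leq M$.
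\item[(L3)] A function $\Phi:G\to\C$ with $|\Phi|\leq1$, such that $\Phi(x\gamma)=\Phi(x)$ and $|\Phi(\exp(V)x)-\Phi(x)|\leq M|V|$ for all $x\in G$, $\gamma\in\Gamma$ and $V\in\fg$.
\item[(L4)] A vector $Y\in\log\Gamma$. We call $|Y|$ the \emph{speed} of the loop.
\end{itemize}
The loop has \emph{frequency} $\xi$, a linear form on the central subalgebra $\fg_t$, if $\Phi(\exp(V)x)=e(\xi(V))\Phi(x)$ for all $V\in\fg_t$.

A subspace of $\R^d$ has \emph{height} $H$ if it is cut out by linear equations with integer coefficients of size at most $H$. An intersection of such subspaces again has height $H$. The symbol $M^*$ stands for $M^{D^C}$, where $C$ depends only on $t$ and may change at each occurrence. Routine operations on loops are collected in Lemma \ref{book}.

A set $\mathcal S\subset\Z$ is \emph{ill-distributed} if it meets at most $2p/3$ residue classes modulo each odd prime $p$. Examples are $\{0\}$ and $\{ax^2+b:x\in\Z\}$ for integers $a,b$.

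\begin{thm}\label{spec}
Let $\chi$ be a loop of step $t$, dimension $D$, complexity $M$ and speed at most $e^M$. Let $v$ be a trigonometric polynomial with $\|v\|_2\leq1$, such that $\widehat v$ is supported on an ill-distributed set. If $|\int_\T v\overline\chi|\geq1/M$, then $\max_n|\widehat v(n)|\geq1/M^*$.
\end{thm}

The proof lowers the step of the loop repeatedly. The idea of inducting on the step, and never on the dimension, is due to Leng \cite{Leng}. It keeps the exponents polynomial in $D$. For closed orbits the reduction has the following short proof.

\begin{lem}\label{step}
Let $\chi$ be as in Theorem \ref{spec}, with frequency $\xi$. Suppose that
\[
\sum_{n\in\mathcal S}|\widehat\chi(n)|^2\geq1/M,
\]
where either $\mathcal S=\{0\}$, or $t\geq2$ and $\mathcal S$ is ill-distributed. Then $Y$ lies in a subalgebra $\fl$ of height $M^*$ with $\xi(\fl_t)=0$.
\end{lem}

\begin{proof}
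The hypothesis gives $\sup|\Phi|\geq1/M$. By (L3), the form $\xi$ therefore takes integer values on $\fg_t\cap\log\Gamma$ and satisfies $|\xi(V)|\leq M^2|V|$. In particular, $\ker\xi$ has height $M^*$.

We use induction on $t$. If $t=1$, then $\chi(\alpha)=\chi(0)e(\alpha\xi(Y))$ with $\xi(Y)\in\Z$. Since $\widehat\chi(0)\neq0$, we have $\xi(Y)=0$ and can take $\fl=\ker\xi$.

Now let $t\geq2$, and let $Q\geq M$ be a parameter to be chosen. Consider the autocorrelations
\begin{equation}\label{auto}
R(\rho)=\int_\T\chi(\alpha+\rho)\overline{\chi(\alpha)}\,d\alpha=\sum_n|\widehat\chi(n)|^2e(n\rho).
\end{equation}
Call a rational number $\rho$ \emph{biased} if its denominator is at most $Q^2$ and $|R(\rho)|>Q^{-3}$.

\emph{Step 1: a biased shift forces a congruence.} Let $\rho=a/q$ be biased, with $q\leq Q^2$, and put
\[
y=\exp(\rho Y),\qquad\Psi(x)=\Phi(xy)\overline{\Phi(x)},\qquad\Gamma'=\Gamma\cap y\Gamma y^{-1}.
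\]
Then $R(\rho)=\int_\T\Psi(\exp(\alpha Y))\,d\alpha$. The function $\Psi$ satisfies (L3) with $\Gamma'$ and $2M$, and $\exp Y\in\Gamma'$. The matrix $qm\rho\ad Y$ is integral, and
\[
\Ad(y^{-1})=\sum_{i<t}\frac{(-\rho\ad Y)^i}{i!}.
\]
Hence $\Gamma'$ satisfies (L2) with $t!\,m(qm)^t$ in place of $m$. This number does not depend on the speed.

The function $\Psi$ is invariant under $\exp\fg_t$. By Lemma \ref{book}(a) it defines a loop of step $t-1$ and complexity $Q^*$ on $\fg/\fg_t$. By Lemma \ref{book}(b), one of its components $\Psi_\zeta$, with a frequency $\zeta$ on $\fg_{t-1}/\fg_t$, defines a loop whose integral has size at least $1/Q^*$. Apply the induction hypothesis with $\mathcal S=\{0\}$ and pull back to $\fg$. We obtain a subalgebra $\fl^\rho\ni Y$ of height $Q^*$, such that $\zeta$ vanishes on the image of $\fl^\rho_{t-1}$.

Let $w\in\fl^\rho_{t-1}\cap\log\Gamma$. Since $[w,Y]\in\fg_t$ is central, we have $\exp(w)y=y\exp(w)\exp(\rho[w,Y])$. Therefore
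\[
\Psi(x\exp w)=e\big(\rho\,\xi([w,Y])\big)\Psi(x)\qquad(x\in G).
\]
The same identity holds for $\Psi_\zeta$, which is a weighted average of left translates of $\Psi$. But $w$ is central modulo $\fg_t$, so we also have $\Psi_\zeta(x\exp w)=e(\zeta(w))\Psi_\zeta(x)=\Psi_\zeta(x)$. As $\Psi_\zeta$ is not identically zero, we conclude that
\begin{equation}\label{cong}
\rho\,\xi([w,Y])\in\Z\qquad\text{for all }w\in\fl^\rho_{t-1}\cap\log\Gamma.
\end{equation}

\emph{Step 2: the sieve.} Let $\mathfrak h$ be the intersection of all the $\fl^\rho$, with $\mathfrak h=\fg$ if no $\rho$ is biased. It is a subalgebra of height $Q^*$ that contains $Y$. The space $\mathfrak h_{t-1}$ is spanned by vectors $w\in m\Z^d$ with $|w|\leq Q^*$. For such a vector put $\Delta=\xi([w,Y])$. This is an integer, because $\exp[w,Y]$ is the commutator of two elements of $\Gamma$. Moreover $|\Delta|\leq e^MQ^{D^{C_1}}$ with $C_1=C_1(t)$.

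Choose $Q=(DM)^{C_2}$, where $C_2=C_2(t)$ is so large that there are more than $10M+D^{C_1}\log_2Q$ odd primes up to $Q$. We claim that $\Delta=0$.

Suppose not. Then the set $\mathcal P$ of odd primes $p\leq Q$ with $p\nmid\Delta$ has $J>8M$ elements. By \eqref{cong}, no fraction with exact denominator $pp'$, where $p,p'\in\mathcal P$, is biased. For $p\in\mathcal P$ let $\psi_p$ be the function on $\Z/p\Z$ of mean zero that equals $1$ on the classes meeting $\mathcal S$ and is constant on the others. Then $|\psi_p|\leq2$. For $p\neq p'$, the product $\psi_p(n)\psi_{p'}(n)$ is a linear combination of at most $Q^2$ phases $e(n\rho)$. The coefficients have size at most $4$, and each $\rho$ has exact denominator $pp'$. Expanding a square as in the square sieve \cite{HB} and using \eqref{auto}, we get
\[
\frac1M\leq\sum_n|\widehat\chi(n)|^2\Big(\frac1J\sum_{p\in\mathcal P}\psi_p(n)\Big)^2\leq\frac4J+\frac4Q\leq\frac8J.
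\]
This contradiction proves the claim.

\emph{Step 3: the subalgebra.} By Step 2, the vector $Y$ lies in
\[
\fl=\{V\in\mathfrak h:[w,V]\in\ker\xi\text{ for all }w\in\mathfrak h_{t-1}\}.
\]
This subspace has height $Q^*\leq M^*$. It contains $[\mathfrak h,\mathfrak h]$, since $[\fg_{t-1},\fg_2]=0$, and so it is a subalgebra. Finally $\fl_t\subset[\mathfrak h_{t-1},\fl]\subset\ker\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
We use induction on $t$. By Lemma \ref{book}(b) we may assume that $\chi$ has a frequency $\xi$, at the cost of replacing $M$ by $M^*$. If $t=1$, then $\chi$ is a constant multiple of a character of $\T$, and the result follows.

Let $t\geq2$ and let $\mathcal S$ be the support of $\widehat v$. By Parseval's identity and the Cauchy--Schwarz inequality, $\sum_{n\in\mathcal S}|\widehat\chi(n)|^2\geq M^{-2}$. Lemma \ref{step} gives a subalgebra $\fl\ni Y$ of height $M^*$ with $\xi(\fl_t)=0$. By Lemma \ref{book}(a), the function $\chi$ is a loop on $\fl/\fl_t$ of step $t-1$, complexity $M^*$ and speed at most $M^*e^M$. The induction hypothesis applies.
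\end{proof}

\section{Lemmata}

Two lemmata connect our integral with loops. The first is the generalised von Neumann inequality of Gowers and of Green and Tao (see \cite[Appendix C]{GT}), written for the torus. For bounded measurable functions $g_j$ on $\T$ put
\[
T(g_1,\dots,g_s)=\int_{\T^r}\prod_{j=1}^sg_j(L_j(\alv))\,e(-\nv\cdot\alv)\,d\alv.
\]

\begin{lem}\label{vN}
If $|g_i|\leq1$ for all $i$, then $|T(g_1,\dots,g_s)|\leq\|g_j\|_{U^{s-1}}$ for each $j$.
\end{lem}

\begin{proof}
Since $r\geq2$, no two of the forms are proportional. For each $i\neq j$ choose $\vv_i\in\Z^r$ with $L_i(\vv_i)=0$ and $L_j(\vv_i)\neq0$. Replace $\alv$ by $\alv+\sum_{i\neq j}\beta_i\vv_i$ and average over all $\beta_i\in\T$. The factor $g_i$ does not depend on $\beta_i$. The character splits into factors that involve at most one $\beta_i$ each. One application of the Cauchy--Schwarz inequality for each $\beta_i$ thus removes every factor except $g_j$. Multiplication by $L_j(\vv_i)$ preserves the measure on $\T$, so what remains is $\|g_j\|_{U^{s-1}}^{2^{s-1}}$.
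\end{proof}

The second is the inverse theorem of Leng, Sah and Sawhney, moved to the circle. We deduce it from their theorem in Appendix \ref{AppB}.

\begin{lem}\label{inverse}
Let $k\geq1$, $H\geq 1$ and $0<\delta\leq1/10$. Let $g:\T\to\C$ have Lipschitz constant at most $H$ and satisfy $|g|\leq1$ and $\|g\|_{U^{k+1}}\geq\delta$. Then there is a loop $\chi$ of step $2k$, dimension $D$, complexity $M$ and speed at most $MH$, such that
\[
\Big|\int_\T g\overline\chi\Big|\geq\frac1M\qquad\text{and}\qquad D,\ \log M\leq(\log(1/\delta))^{O_k(1)}.
\]
\end{lem}

\section{Decomposition by size and proof of Theorem \ref{minor}}

We split the integral according to the size of the normalised sums $u_j$. Where one of them is large, absolute values suffice.

\begin{prop}\label{large}
Let $2\leq K\leq\sqrt X$, and let $\Omega$ be the set of $\alv\in\T^r$ with
\[
\max_j|u_j(L_j(\alv))|>K\qquad\text{and}\qquad\min_j|u_j(L_j(\alv))|\leq\sqrt X/K.
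\]
Then
\[
\int_\Omega\prod_{j=1}^s|u_j(L_j(\alv))|\,d\alv\ll\LL^{7r+4}K^{-1/(s+1)}.
\]
\end{prop}

On the rest of the torus there is cancellation.

\begin{prop}\label{typical}
There is $\kappa=\kappa(r)\in(0,1)$ with the following property. If $|\nv|\leq X^3$, and $g_2,\dots,g_s$ are bounded by $1$ and have Lipschitz constant at most $X^3$, then
\[
|T(u_1,g_2,\dots,g_s)|\leq\exp(-\LL^\kappa).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{minor}]
Take $c=\kappa/2$. For $j\geq2$ let $u_j^\flat=u_j\min(1,K/|u_j|)$. This truncation does not increase the Lipschitz constant. Let $\Pi$ and $\Pi^\flat$ be the integrands of $T(u_1,\dots,u_s)$ and $T(u_1,u_2^\flat,\dots,u_s^\flat)$. The integral in the theorem is $X^{2r}$ times
\[
\int_{\T^r\setminus\Ma}\Pi=\int_{\T^r}\Pi^\flat-\int_\Ma\Pi^\flat+\int_{\T^r\setminus\Ma}(\Pi-\Pi^\flat).
\]
By Proposition \ref{typical}, the first term on the right has size at most $K^{s-1}\exp(-\LL^\kappa)$. The second has size at most $K^{s-1}\|u_1\|_2|\Ma|^{1/2}\leq K^{s-1}X^{-1/2}$. Both are $O(1/K)$. In the third, the integrand vanishes outside $\Omega$ and is bounded by $2|\Pi|$. Proposition \ref{large} completes the proof.
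\end{proof}

The fourth moment of $u_j$ just fails to prove Proposition \ref{large}. The extra saving comes from pairing a high moment of a representation function with the Hausdorff--Young inequality, a device used by Keil in the proof of \cite[Theorem 4.1]{Keil}.

\begin{proof}[Proof of Proposition \ref{large}]
For $n\neq0$ the equation $x^2-y^2=n$ has at most $\tau(|n|)$ solutions in positive integers. The Fourier coefficients of $h_j=|u_j|^2$ therefore satisfy
\begin{equation}\label{coef}
\widehat h_j(0)\leq1,\qquad|\widehat h_j(n)|\leq\tau(|n|)/X\quad(0<|n|\leq X^2),
\end{equation}
and vanish for $|n|>X^2$. Recall that $\sum_{n\leq X^2}\tau(n)^2\ll X^2\LL^3$ and $\sum_{n\leq X^2}\tau(n)^4\ll X^2\LL^{15}$. The first bound gives $\|u_j\|_4^4\ll\LL^3$.

Let $K_1,\dots,K_s$ be powers of two between $1$ and $2\sqrt X$. Put $E_j=\{K_j/2<|u_j|\leq K_j\}$ if $K_j>1$, and $E_j=\{|u_j|\leq1\}$ if $K_j=1$. Then $|E_j|\ll\LL^3K_j^{-4}$. The set
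\[
E=\{\alv\in\T^r:L_j(\alv)\in E_j\text{ for all }j\}
\]
contributes at most $I=K_1\cdots K_s|E|$ to the integral. There are $O(\LL^s)$ such sets, so it suffices to prove $I\ll\LL^{3r+4}K^{-1/(s+1)}$ whenever $E$ meets $\Omega$. Relabel so that $K_1\geq\dots\geq K_s$. Then $K_1>K$ and $K_s\leq2\sqrt X/K$.

Using only the first $r$ conditions that define $E$, we get
\begin{equation}\label{first}
I\ll\LL^{3r}\frac{K_{r+1}\cdots K_s}{(K_1\cdots K_r)^3}\leq\LL^{3r}\frac{K_s}{K_1}.
\end{equation}
Indeed, the numerator has $3r$ factors that are at most $K_r$, and the denominator has $3r$ factors that are at least $K_r$.

For a second bound we use the first $r+1$ conditions. The integer relations between $\cv_1,\dots,\cv_{r+1}$ are the multiples of a single relation $\sum_jb_j\cv_j=\mathbf 0$, and every $b_j$ is non-zero by condition (ii). Since $\mathbf 1_{E_1}\leq4K_1^{-2}h_1$, orthogonality gives
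\[
|E|\leq4K_1^{-2}\sum_{n\in\Z}|\widehat h_1(b_1n)|\prod_{j=2}^{r+1}|\widehat{\mathbf 1}_{E_j}(b_jn)|.
\]
Put $\mu=\max_j|E_j|\ll\LL^3K_s^{-4}$. The term $n=0$ of the sum is at most $\mu^r$. For $n\neq0$ we bound the factors with $j\geq4$ by $\mu$, and apply H\"older's inequality with exponents $4,\frac83,\frac83$ to the other three. By \eqref{coef} and the Hausdorff--Young inequality,
\[
\Big(\sum_{n\neq0}|\widehat h_1(n)|^4\Big)^{1/4}\ll X^{-1/2}\LL^4,\qquad\|\widehat{\mathbf 1}_{E_j}\|_{8/3}\leq\mu^{5/8}.
\]
These terms therefore sum to $O(X^{-1/2}\LL^4\mu^{r-3/4})$. It follows that
\begin{equation}\label{second}
I\ll\LL^{3r+4}\Big(\frac{K_1}{K_s}\Big)^s\,\frac{1+K_s^3X^{-1/2}}{K_1^2}\ll\LL^{3r+4}\Big(\frac{K_1}{K_s}\Big)^s\frac1K.
\end{equation}
Multiplying \eqref{second} by the $s$th power of \eqref{first} gives the required bound for $I$.
\end{proof}

It remains to prove Proposition \ref{typical}. The inverse theorem cannot be applied to $u_1$, which is unbounded, and truncating $u_1$ would destroy its spectrum. We keep $u_1$ intact and turn the other functions into loops by passing to dual functions. Manners \cite{Man2} calls this step stashing.

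\begin{proof}[Proof of Proposition \ref{typical}]
Put $\lambda=\LL^\kappa$ and suppose that $|T(u_1,g_2,\dots,g_s)|>e^{-\lambda}$. In this proof a quantity is \emph{moderate} if it is at most $\exp(\lambda^C)$, where $C$ depends only on $r$. A loop is \emph{admissible} if it has step $2(s-2)$, dimension $\lambda^{O_r(1)}$, moderate complexity, and speed at most $X^3$ times a moderate quantity.

We replace $g_2,\dots,g_s$ by admissible loops, one at a time, while keeping $1/|T|$ moderate. Suppose we have reached the index $j$, that $|T|\geq\delta$ with $1/\delta\geq 10$ moderate, and that all the functions have Lipschitz constant at most $H\geq X^3$ with $H/X^3$ moderate. Let $\mathcal D(\beta)$ be the mean value of
\[
u_1(L_1(\alv))\prod_{i\neq1,j}g_i(L_i(\alv))\,e(-\nv\cdot\alv)
\]
over the coset $\{\alv\in\T^r:L_j(\alv)=\beta\}$. On each such coset $L_1$ is uniformly distributed. Hence $|\mathcal D|\leq\|u_1\|_1\leq1$, and $\mathcal D$ has Lipschitz constant $O(H)$.

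We have $T=\int_\T g_j\mathcal D$. Putting $\overline{\mathcal D}$ in the place of $g_j$ thus gives the value $\|\mathcal D\|_2^2\geq\delta^2$. The points with $|u_1|>2\delta^{-2}$ contribute at most $\delta^2/2$ to this value, because $\|u_1\|_2\leq1$. Lemma \ref{vN}, applied to what is left, gives $\|\mathcal D\|_{U^{s-1}}\geq\delta^4/4$. By Lemma \ref{inverse} there is an admissible loop $\chi_j$ for which $1/|\int_\T\chi_j\mathcal D|$ is moderate. We replace $g_j$ by $\chi_j$. Its Lipschitz constant is at most its complexity times its speed, so the process can continue.

At the end $1/|T(u_1,\chi_2,\dots,\chi_s)|$ is moderate. Replace $\alv$ by $\alv+\beta\cv_1$, average over $\beta\in\T$, and fix a suitable $\alv$. Then $1/|\int_\T v\overline\chi|$ is moderate, where
\[
v(\beta)=u_1\big(L_1(\alv+\beta\cv_1)\big)\,e(-\beta\,\nv\cdot\cv_1),\qquad
\overline{\chi(\beta)}=\prod_{j=2}^s\chi_j\big(L_j(\alv+\beta\cv_1)\big).
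\]
By Lemma \ref{book}(d), the function $\chi$ is an admissible loop. Since $\LL$ is moderate, its speed is at most $e^M$ for a moderate $M$.

We have $\|v\|_2\leq1$ and $|\widehat v|\leq X^{-1/2}$, and $\widehat v$ is supported on the ill-distributed set $\{L_1(\cv_1)x^2-\nv\cdot\cv_1:x\in\Z\}$. Theorem \ref{spec} now shows that $X^{1/2}$ is moderate. This means $\LL/2\leq\LL^{C\kappa}$ for some $C=C(r)\geq 1$, which is false for $\kappa=1/(2C)$ and large $X$.
\end{proof}

\section{The main term}

This part of the argument is classical. Put
\[
W(q,b)=\frac1{\phi(q)}\sum_{\substack{h\bmod q\\(h,q)=1}}e(bh^2/q),\qquad w(\beta)=\int_0^1e(\beta y^2)\,dy,
\]
and define
\begin{equation}\label{SJ}
\begin{split}
\Sing(\nv)&=\sum_{q=1}^\infty\ \sum_{\substack{\av\bmod q\\(\av,q)=1}}\ \prod_{j=1}^sW(q,L_j(\av))\,e(-\nv\cdot\av/q),\\
\Int(\mathbf z)&=\int_{\R^r}\prod_{j=1}^sw(L_j(\bev))\,e(-\mathbf z\cdot\bev)\,d\bev.
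\end{split}
\end{equation}

\begin{prop}\label{major}
The series and the integral in \eqref{SJ} converge absolutely, and $\Int$ has compact support. If $P$ is a fixed positive power of $\LL$, then
\[
\int_{\Ma(P)}\prod_{j=1}^sS(L_j(\alv))\,e(-\nv\cdot\alv)\,d\alv=\Sing(\nv)\,\Int(\nv/X^2)\,X^{2r}+O(X^{2r}P^{-1/3}).
\]
\end{prop}

\begin{proof}
We use the standard bounds $W(q,b)\ll_\epsilon(q/(q,b))^{-1/2+\epsilon}$ and $w(\beta)\ll(1+|\beta|)^{-1/2}$.

Let $(\av,q)=1$. A prime power that divides $q$ and $r$ of the numbers $L_j(\av)$ also divides the determinant of the corresponding vectors $\cv_j$. Hence $\prod_j(q,L_j(\av))\ll q^{r-1}$. The terms of $\Sing(\nv)$ with a given $q$ thus have total size
\[
\ll q^{r-(3r+1)/2+1/6}\leq q^{-4/3}.
\]
Similarly, at least $3r+1$ of the numbers $|L_j(\bev)|$ are $\gg|\bev|$, so the integrand of $\Int$ is $O((1+|\bev|)^{-(3r+1)/2})$. This proves absolute convergence. It also shows that the ranges $q>P$ and $|\bev|>P$ contribute $O(P^{-1/3})$.

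By Fourier inversion, $\Int$ is the continuous density of the random vector $\sum_j\cv_jy_j^2$, where $\mathbf y$ is uniform on $[0,1]^s$. So it has compact support.

For $q\leq P$ and $\beta\ll P$, the Siegel--Walfisz theorem and partial summation give
\[
S(b/q+\beta X^{-2})=XW(q,b)w(\beta)+O(X\exp(-\LL^{1/3})).
\]
The boxes that form $\Ma(P)$ are disjoint and have total measure $O(P^{2r+1}X^{-2r})$. Insert the approximation, integrate over the boxes and complete the series and the integral. This gives the stated formula, since $s-2r=2r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main} and the continuity of $\Int$, it suffices to show that $\Sing(\nv)>0$ and $\Int(\mathbf 0)>0$. The Jacobian matrix of \eqref{sys} has columns $2x_j\cv_j$, so it has rank $r$ at every point with non-zero coordinates.

After scaling, the real solution lies in $(0,1)^s$, and $\mathbf y\mapsto\sum_j\cv_jy_j^2$ is a submersion there. The density $\Int$ is therefore positive at $\mathbf 0$.

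The inner sum in $\Sing(\nv)$ is multiplicative in $q$, so $\Sing(\nv)=\prod_p\sigma_p$ is an absolutely convergent product. By orthogonality,
\[
\sigma_p=\lim_{k\to\infty}p^{kr}\phi(p^k)^{-s}N(p^k),
\]
where $N(p^k)$ counts the solutions of \eqref{sys} in reduced residues modulo $p^k$. Hensel's lemma, applied at the given solution in units, gives $N(p^k)\gg_pp^{k(s-r)}$. Hence every $\sigma_p$ is positive.
\end{proof}

\appendix

\section{Operations on loops}\label{AppA}

We use the notation of Section \ref{sec-loops}. By Cramer's rule, a subspace of height $M$ has a basis of integer vectors of size $M^*$. Conversely, a subspace spanned by integer vectors of size $M$ has height $M^*$. In particular, if $\fl$ is a subalgebra of height $M$, then each $\fl_i$ has height $M^*$.

\begin{lem}\label{book}
Let $\chi$ be a loop of step $t$, dimension $D$ and complexity $M$.
\begin{itemize}
\item[(a)] Let $\fl\ni Y$ be a subalgebra and $\fk\subset\fl\cap\fg_t$ a subspace, both of height $M$. If $\Phi$ is invariant under $\exp\fk$, then $\chi$ is a loop on $\fl/\fk$ of complexity $M^*$ and speed at most $M^*|Y|$. A subspace of $\fl/\fk$ of height $H\geq M$ pulls back to a subspace of height $H^*$.
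\item[(b)] The function $\Phi$ is uniformly within $1/(2M)$ of a sum of at most $M^*$ components $\Phi_\xi$. Each $\Phi_\xi$ is a weighted average of left translates of $\Phi$ by elements of $\exp\fg_t$, satisfies \textup{(L3)}, and has frequency $\xi$.
\item[(c)] If $x\in G$ and $\Ad(x)Y=Y$, then $\alpha\mapsto\Phi(x\exp(\alpha Y))$ is a loop on $\fg$ of complexity $M^*$ and speed at most $M^*|Y|$.
\item[(d)] For $a\in\Z$ and $b\in\R$, the function $\chi(a\alpha+b)$ and its conjugate are loops on $\fg$ of complexity $M^*$ and speed at most $M^*|aY|$. A product of two loops of step $t$, dimension $D$ and complexity $M$ is a loop of step $t$, dimension $2D$ and complexity $M^2$. Its speed is the larger of the two speeds.
\end{itemize}
\end{lem}

\begin{proof}
(a) Choose integer vectors of size $M^*$ in $\fl$ whose images form a basis of $\fl/\fk$. The resulting coordinate map $\fl\to\R^{d'}$ is given by a rational matrix whose entries and common denominator have size $M^*$. After multiplying the basis by this denominator, the structure constants are integers of size $M^*$. Take the image of $\Gamma\cap\exp\fl$ as the new subgroup. Properties (L2)--(L4) and the claim about heights follow from the bounds for the basis and the coordinate map.

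(b) The group $\Lambda=\fg_t\cap\log\Gamma$ is a lattice in $\fg_t$. It contains a spanning set of vectors of size $M^*$, so it has a basis of such vectors. The torus $\fg_t/\Lambda$ acts on $G/\Gamma$, and in the coordinates given by this basis $\Phi$ has Lipschitz constant $M^*$ along each orbit. Convolve with a product of Fej\'er kernels of sufficiently large order $M^*$. The error is at most $1/(2M)$, and the result is a sum of at most $M^*$ functions
\[
\Phi_\xi(x)=c_\xi\int_{\fg_t/\Lambda}\Phi(\exp(V)x)\,e(-\xi(V))\,dV,\qquad0\leq c_\xi\leq1.
\]
They inherit (L3) because $\fg_t$ is central.

(c) We first write $x=\varepsilon\gamma$ with $\gamma\in\Gamma$ and $|\log\varepsilon|\leq M^*$. Suppose that $x\in\varepsilon\exp(V)\Gamma$ with $|\log\varepsilon|\leq M^*$ and $V\in\fg_i$. Choose $V'\in\fg_i\cap m\Z^d$ with $|V-V'|\leq M^*$. Then $x\in\varepsilon\exp(V-V')\exp(\fg_{i+1})\Gamma$. After $t$ such steps we have the factorisation.

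Now $\Phi(x\exp(\alpha Y))=\Phi(\varepsilon\exp(\alpha Y'))$, where
\[
Y'=\Ad(\gamma)Y=\Ad(\varepsilon^{-1})Y.
\]
The first expression shows that $Y'\in\log\Gamma$, and the second that $|Y'|\leq M^*|Y|$. The function $y\mapsto\Phi(\varepsilon y)$ satisfies (L3) with $M^*$, because $\Ad(\varepsilon)$ has norm at most $M^*$.

(d) For the first claim apply (c) with $x=\exp(bY)$ and $aY$ in place of $Y$. For the second take the direct sum of the two Lie algebras.
\end{proof}

\section{From a large Gowers norm to a loop}\label{AppB}

We start from the following result \cite[Theorem 1.2]{LSS}. Filtered nilmanifolds, their complexity and their metric are defined as in \cite{LSS} and \cite[Section 2]{Leng}.

\begin{thm}[Leng, Sah and Sawhney]\label{LSS}
Let $0<\delta\leq1/10$, and let $a:\{1,\dots,q\}\to\C$ satisfy $|a|\leq1$ and $\|a\|_{U^{k+1}[q]}\geq\delta$. Then there are a nilmanifold $N/\Gamma_0$ of degree $k$, dimension at most $D$ and complexity at most $M$, a polynomial sequence $h:\Z\to N$, and a function $F$ on $N/\Gamma_0$ with $|F|\leq1$ and Lipschitz constant at most $M$, such that
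\[
\Big|\frac1q\sum_{n=1}^qa(n)\overline{F(h(n)\Gamma_0)}\Big|\geq\frac1M\qquad\text{and}\qquad D,\ \log M\leq(\log(1/\delta))^{O_k(1)}.
\]
\end{thm}

We have to make the orbit $h(n)\Gamma_0$ linear and closed. The lift below combines two known constructions, the linearisation in \cite[Appendix C]{GTZ} and the periodisation of Manners \cite{Man1}.

\begin{proof}[Proof of Lemma \ref{inverse}]
\emph{Discretisation.} Write $1$ as a sum of eight tent functions on $\T$, each supported on an arc of length $1/4$. One of them, say $\psi$, satisfies $\|g\psi\|_{U^{k+1}}\geq\delta/8$. By Lemma \ref{book}(d) we may translate $g$, so we assume that $\psi$ is supported on $[1/8,3/8]$. Let $\varphi$ be the tent function of height $1$ on $[0,1]$. Put $q=\lceil CH\delta^{-2^{k+1}}\rceil$ with a large $C=C(k)$, and
\[
a(n)=2\int_0^1(g\psi)\Big(\frac{n+\theta}q\Big)\varphi(\theta)\,d\theta=(g\psi)(n/q)+O(H/q).
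\]
Then $|a|\leq1$. Comparing the integral that defines the Gowers norm with its Riemann sum gives $\|a\|_{U^{k+1}(\Z/q\Z)}\gg_k\delta$. The support of $a$ lies in an interval of length less than $q/2$, so every cube modulo $q$ in this support is a cube in $\Z$. Hence $\|a\|_{U^{k+1}[q]}\gg_k\delta$.

Theorem \ref{LSS} now gives $|\int_\T g\overline\chi|\geq1/(2M)$, where
\begin{equation}\label{chi}
\chi(\alpha)=\varphi(\{q\alpha\})\,\psi(\alpha)\,F\big(h(\lfloor q\alpha\rfloor)\Gamma_0\big)\qquad(0\leq\alpha<1).
\end{equation}
It remains to show that $\chi$ is a loop of step $2k$, dimension $O_k(D)$, complexity $M^*$ and speed at most $M^*q$.

\emph{The Lie algebra.} Let $N=N_0=N_1\supset\dots\supset N_{k+1}=\{1\}$ be the filtration. Multiply the Mal'cev basis of $\log N$ by a common denominator of its structure constants, and use this basis to identify $\log N$ with $\R^d$. The structure constants are now integers of size $M^*$, and each $\log N_i$ is a coordinate subspace. The maps between exponential and Mal'cev coordinates are polynomials of degree $O_k(1)$ without constant term, whose coefficients are rationals of height $M^*$ (see \cite[Appendix B]{Leng}). Thus $\Gamma_0$ and $F$ satisfy (L2) and (L3) with $M^*$. Also $\log h(n)=\sum_{i\leq k}n^iP_i$ with $P_i\in\log N_i$.

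Let $\fp$ be the Lie algebra of polynomials
\[
P(x,y)=\sum_{i,j\geq0}x^iy^jP_{ij},\qquad P_{ij}\in\log N_{i+j},
\]
with the pointwise bracket. Put $\fg=\fp\oplus\R\partial_x\oplus\R\partial_y$, where $\partial_x$ and $\partial_y$ commute and act on $\fp$ by differentiation. An iterated bracket vanishes if it contains more than $k$ elements of $\fp$, or more than $k$ of the derivations. Hence $\fg_{2k+1}=0$. The monomial basis, together with $\partial_x$ and $\partial_y$, gives (L1).

\emph{The subgroup.} For $z\in\R^2$ put $\sigma_z=\exp(z_1\partial_x+z_2\partial_y)$. Each element of $G$ is uniquely of the form $\sigma_z\eta$, where $\eta\in\exp\fp$ is a map $\R^2\to N$, and we have $\sigma_z\eta\sigma_z^{-1}=\eta(\cdot+z)$. Define
\[
\Gamma=\{\sigma_z\eta:z\in\Z^2,\ \eta(\Z^2)\subset\Gamma_0\}.
\]
Let $m$ be the integer in (L2) for $\Gamma_0$. If $\log\eta$ has coefficients in $m\Z$, then $\eta(\Z^2)\subset\Gamma_0$. Conversely, if $\eta(\Z^2)\subset\Gamma_0$, then interpolation shows that $\log\eta$ has coefficients in $(k!^2m)^{-1}\Z$. By the Baker--Campbell--Hausdorff formula, $\Gamma$ satisfies (L2) with $M^*$.

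\emph{The function.} Define
\[
\Phi(\sigma_z\eta)=\varphi(\{z_1\})\,\psi(\{z_2\})\,F\big(\eta(\lfloor z_1\rfloor,\lfloor z_2\rfloor)\Gamma_0\big).
\]
This function is right invariant under $\Gamma$, so in checking (L3) we may assume that $z\in[0,1)^2$. Left multiplication by $\sigma_{z'}$ changes $\Phi$ by $O(|z'|)$, because $\varphi$ and $\psi$ are Lipschitz and vanish at $0$ and $1$. Left multiplication by $\exp P$, where $P\in\fp$, replaces $\eta(0)$ by $\exp(P(-z))\eta(0)$ and changes $\Phi$ by at most $M^*|P|$. This proves (L3) with $M^*$ for small $V$, and the general case follows by subdividing $V$.

\emph{The orbit.} Take
\[
Y=q\partial_x+\partial_y\in\log\Gamma,\qquad\eta_0(x,y)=h(x-qy).
\]
Then $\eta_0\in\exp\fp$ and $\Ad(\eta_0)Y=Y$. For $0\leq\alpha<1$ we have
\[
\Phi(\eta_0\exp(\alpha Y))=\Phi(\sigma_{(q\alpha,\alpha)}\eta_0)=\chi(\alpha)
\]
by \eqref{chi}. Lemma \ref{book}(c) shows that $\chi$ is a loop with the required parameters.
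\end{proof}

\end{document}
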